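\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\DD{{\mathbb D}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\fB{{\mathfrak B}}
\def\fG{{\mathfrak G}}
\def\fsl{{\mathfrak{sl}}}
\def\hg{{\widehat{\mathfrak g}}}
\def\hh{{\widehat{\mathfrak h}}}
\def\SD{{\mathsf{SD}}}
\def\pl{\operatorname{pl}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title{Strange duality for curves with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strange duality in all ranks, levels and degrees for every reduced complex projective curve. The theta functions on the stack of vector bundles with fixed determinant are dual to those on the stack of all coherent sheaves. For seminormal curves the latter stack can be replaced by the projective variety of semistable sheaves. We show that in general it cannot.
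\end{abstract}
\maketitle

\section{Introduction}

Throughout, $C$ is a reduced projective curve over $\CC$, with irreducible components $C_i$. Nothing is assumed about its singularities. Fix an integer $r\geq 1$, a line bundle $\Lambda$ on $C$, and a tuple $k=(k_i)$ of positive integers.

Two moduli stacks are attached to these data. The first, $\cS$, parametrizes vector bundles $E$ of rank $r$ with an isomorphism $\det E\cong\Lambda$. For a coherent sheaf $F$ of rank $\rk_iF$ along $C_i$, the number
$$\chi_\Lambda(F)=\chi(E\otimes F)=r\chi(F)+\sum_i\deg(\Lambda|_{C_i})\rk_iF$$
does not depend on $E$. The second stack, $\cC$, parametrizes all coherent sheaves $F$ with
$$\rk_iF=k_i,\qquad \chi_\Lambda(F)=0.$$
These sheaves may have torsion, and $\cC$ carries its natural, possibly non-reduced, structure.

On $\cS\times\cC$, the line bundle $\det R\Gamma(E\otimes F)^{-1}$ has a canonical section $\theta$, which vanishes where $h^0(E\otimes F)\neq0$. By Lemma \ref{seesaw} below, this line bundle splits as $\cL\boxtimes\Theta$. Here $\cL$ is the determinant bundle of level $k_i$ along $C_i$. Contraction with $\theta$ defines, up to a scalar, the strange duality map
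$$\SD:H^0(\cS,\cL)^\vee\longrightarrow H^0(\cC,\Theta).$$

The usual formulation involves semistable sheaves instead. Call $F$ \emph{semistable} if $\chi_\Lambda(F)=0$ and $\chi_\Lambda(F')\leq0$ for all subsheaves $F'$. After twisting $E$ and $F$ by inverse line bundles we may assume $\Lambda^{-1}$ ample, and this becomes Simpson's semistability for that polarization \cite{S}. Let $U$ be the projective moduli space of the semistable sheaves in $\cC$, with its reduced structure. The line bundle $\Theta$ descends to $U$ by Kempf's lemma \cite{DN}. Note that $\theta(E,F)\neq0$ forces $F$ to be semistable.

For smooth $C$, the duality between $H^0(\cS,\cL)$ and $H^0(U,\Theta)$ was proved for $k=1$ in \cite{BNR} and conjectured in general in \cite{Bea}, \cite{DT}. Generic curves were treated by Abe \cite{A} for $r=2$ and by Belkale \cite{Bel1} for all $r$. Marian and Oprea \cite{MO1} proved the conjecture for all smooth curves and all degrees. Other proofs are in \cite{Bel2}, \cite{P}, and Oudompheng \cite{O} obtained the parabolic version. Nodal curves serve as an intermediate step in \cite{A}, \cite{Bel1}, \cite{P}, and the problem of extending the duality to the boundary of the moduli space of curves is raised in \cite{MO2}. For stable curves, Belkale and Fakhruddin \cite{BF} identify theta functions on $\cS$ with conformal blocks.

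Our main result removes the smoothness hypothesis from the theorem of Marian and Oprea.

\begin{theorem}\label{main}
For every reduced projective curve $C$, and all $r$, $\Lambda$ and $k$, the map $\SD$ is an isomorphism of finite dimensional vector spaces.
\end{theorem}

The curve need not be irreducible, Gorenstein or smoothable. When the singularities are mild, the theorem takes its classical form. Recall that $C$ is seminormal if it is analytically a union of coordinate axes near each point. Smooth curves and stable curves are seminormal.

\begin{theorem}\label{seminormal}
If $C$ is seminormal, the restriction $H^0(\cC,\Theta)\to H^0(U,\Theta)$ is an isomorphism. Hence $\theta$ induces $H^0(\cS,\cL)^\vee\cong H^0(U,\Theta)$.
\end{theorem}

One might hope for this form of the duality on every reduced curve. It is false.

\begin{theorem}\label{counter}
\begin{itemize}
\item[(i)] There is a connected reduced curve of arithmetic genus $5$ on which, for $r=2$ and suitable $\Lambda$ and $k$, we have $H^0(\cS,\cL)\neq0$ although no sheaf in $\cC$ is semistable.
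\item[(ii)] There is an integral curve on which, for $r=2$, $\Lambda=\cO$ and $k=1$, the map $H^0(\cS,\cL)^\vee\to H^0(U,\Theta)$ is not injective.
\end{itemize}
\end{theorem}

In (i), no choice of scheme structure on $U$ can restore the duality. For integral curves, we leave open whether the non-reduced moduli scheme of semistable sheaves can replace $\cC$. Theorem \ref{main} itself fails for non-reduced curves, see Remark \ref{double}.

\vskip.1in
The proof of Theorem \ref{main} compares $C$ with its normalization. Let $R$ be the completion of $\cO_C$ along the singular points. The $R$-modules of rank $k$ have Pl\"ucker vectors in a fermionic Fock space, and these vectors are invariant under $\fsl_r(R)$. The main point is that they span all the invariants, once torsion and nilpotent parameters are allowed, and that every theta function is linear in them. This is a statement of classical invariant theory (Proposition \ref{howe}). It is close in spirit to Procesi's work on trace identities \cite{Pr}, and to the description of semi-invariants of quivers with relations by Derksen and Weyman \cite{DW}. We combine it with two known results: the branching rule of Frenkel and Hasegawa \cite{F}, \cite{H}, and Oudompheng's theorem on the normalization. The branching rule was applied to rank-level duality earlier in \cite{NT} and \cite{P}.

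Section 2 constructs $\SD$ and reduces Theorem \ref{main} to two propositions. Section 3 contains the invariant theory, and Section 4 proves the two propositions. Theorems \ref{seminormal} and \ref{counter} are proved in Section 5.

\section{The duality map}

We allow $C$ to be disconnected, so that this section also applies to its normalization.

The stack $\cS$ is smooth. Fix an ample line bundle $\cO(1)$ on $C$. For large $n$, a given $E$ contains $\cO(-n)^{r-1}$ as a subbundle, so it lies in the image of the vector space
$$\operatorname{Ext}^1\bigl(\Lambda((r-1)n),\cO(-n)^{r-1}\bigr).$$
Hence $\cS$ is irreducible. A function on $\cS$ is unchanged when the extension class is rescaled, so $H^0(\cS,\cO)=\CC$. For any line bundle $\cL$ on $\cS$ and any $\CC$-algebra $T$ we have
\begin{equation}\label{kunneth}
H^0(\cS\times\operatorname{Spec}T,\cL)=H^0(\cS,\cL)\otimes T.
\end{equation}
Indeed, this holds over a dense quasi-compact open substack. The sections of $\cL$ which occur there are obtained by applying linear forms on $T$, so they are defined on all of $\cS$.

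For a vector space $B$, the \emph{coefficients} of an element of $B\otimes T$ are its images in $B$ under the linear forms on $T$.

Write $\mathcal D(E,F)=\det R\Gamma(E\otimes F)^{-1}$. Choose $E_0\in\cS$ and a sheaf $F_0$ of multirank $k$, and set
$$\cL=\mathcal D(\,\cdot\,,F_0),\qquad \Theta=\mathcal D(E_0,\,\cdot\,).$$
We fix a trivialization of $\cL$ at $E_0$.

\begin{lemma}\label{seesaw}
For every flat family $F$ of sheaves of multirank $k$ over a base $S$, there is a unique isomorphism $\mathcal D\cong\cL\boxtimes\Theta$ on $\cS\times S$ which is the identity along $\{E_0\}\times S$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{kunneth} and $H^0(\cS,\cO)=\CC$. It therefore suffices to find some isomorphism locally on $S$, which we may take of finite type. The line bundle
$$\mathcal N(F)=\mathcal D(E,F)\otimes\mathcal D(E_0,F)^{-1}$$
is multiplicative in exact sequences.

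We claim that $\mathcal N(W)$ is trivial for a flat family $W$ of sheaves of finite length. Locally on $\cS\times S$, the bundles $E$ and $E_0$ are isomorphic on the support of $W$, compatibly with their determinants. Such an isomorphism trivializes $\mathcal N(W)$. Two choices differ by a matrix of determinant $1$ over a commutative ring acting on $W$. Such a matrix acts on $W^{\oplus r}$ with determinant $1$. The local trivializations therefore glue.

Let $\mathcal J_i\subset\cO_C$ be the ideal of the union of the components other than $C_i$, and put $F_1=\bigoplus_i\mathcal J_i(-n)^{k_i}$. Near a given point of $S$, and for large $n$, general sections of $F(n)$ define a map $F_1\to F$ which is injective on every fiber. Its cokernel is flat and of finite length. For large $n$ the same holds for $F_0$. Thus $\mathcal N(F)\cong\mathcal N(F_1)\cong\mathcal N(F_0)$.
\end{proof}

By the lemma and \eqref{kunneth}, a linear form on $H^0(\cS,\cL)$ can be applied to $\theta$ over each affine chart of $\cC$. This defines $\SD$. The next two statements are proved in Section 4.

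\begin{proposition}\label{span}
The space $H^0(\cS,\cL)$ is finite dimensional. It is spanned by the coefficients of the sections $\theta(\,\cdot\,,F)$, where $F$ runs over the points of $\cC$ with values in local Artin algebras.
\end{proposition}

\begin{proposition}\label{bound}
We have $h^0(\cC,\Theta)\leq h^0(\cS,\cL)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
A linear form in the kernel of $\SD$ kills all coefficients of all $\theta(\,\cdot\,,F)$. It is zero by Proposition \ref{span}. So $\SD$ is injective, and Proposition \ref{bound} shows that it is surjective.
\end{proof}

\section{Pl\"ucker vectors and invariants of $\fsl_r(R)$}

In this section $R$ is a finite dimensional commutative $\CC$-algebra and $V$ is a finite dimensional $R$-module. Let $W=\CC^d$ and $N=rd$. Consider the affine scheme
$$Y=\{(\rho,\xi):\ \rho:R\to\operatorname{End}W\text{ an algebra map},\ \ \xi:W\to V\text{ an $R$-linear map}\}.$$
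Let $\CC[Y]_r$ be the space of $SL(W)$-invariant functions on $Y$ of degree $N$ in $\xi$. For a generator $\omega$ of $\bigwedge^N(\CC^r\otimes W)$, define the Pl\"ucker vector
$$\pl=\textstyle\bigwedge^N(1\otimes\xi)(\omega)\in\bigwedge^N(\CC^r\otimes V)\otimes\CC[Y]_r.$$
It is killed by $\fsl_r(R)$, which acts on $\CC^r\otimes W$ with trace zero.

\begin{proposition}\label{howe}
The map $\ell\mapsto\ell(\pl)$ is an isomorphism
$$\CC[Y]_r^\vee\longrightarrow\textstyle\bigwedge^N(\CC^r\otimes V)^{\fsl_r(R)}.$$
\end{proposition}

\begin{proof}
We may assume $d\geq1$. For $a\in R$, let $a^{(i)}$ denote its action on the $i$-th factor of $V^{\otimes N}$, and put
$$t(a)=\frac1r\sum_{i=1}^Na^{(i)}.$$
These operators commute with $R^{\otimes N}$ and with the symmetric group $S_N$.

\vskip.05in
\emph{Step 1: the invariants.} Let $\widetilde Y\supset Y$ be the vector space of all pairs of linear maps $(\rho,\xi)$. For a word $w$ in elements of $R$, let $\rho(w)$ be the product of the images of its letters. The space $\mathsf S=(W^{\otimes N})^{SL(W)}$ is the irreducible $S_N$-module given by the rectangle $(r^d)$ with $d$ rows. Put
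$$I_m=\CC[S_{N+m}]\otimes_{\CC[S_N]}\mathsf S.$$
By Schur--Weyl duality, $\pi\otimes\epsilon\mapsto\pi\circ(\epsilon\otimes1)$ is a surjection
$$I_m\longrightarrow\overline I_m=\Hom_{SL(W)}(W^{\otimes m},W^{\otimes(N+m)}).$$
Its kernel is the sum of the isotypic components with more than $d$ rows.

The $SL(W)$-invariants on $\widetilde Y$ of degree $N$ in $\xi$ and $m$ in $\rho$ are the $S_N\times S_m$-coinvariants of $(V^\vee)^{\otimes N}\otimes R^{\otimes m}\otimes\overline I_m$. Explicitly, $a_1,\ldots,a_m$ and $\pi\otimes\epsilon$ give the $V^{\otimes N}$-valued function obtained from
$$\bigl(\xi^{\otimes N}\otimes\rho(a_1)\otimes\cdots\otimes\rho(a_m)\bigr)\circ\pi\circ(\epsilon\otimes1)$$
by taking the trace over the last $m$ factors. Following the cycles of $\pi$, we write this function as
\begin{equation}\label{word}
c=\prod_j\tr\rho(u_j)\cdot\bigl(\xi\rho(w_1)\otimes\cdots\otimes\xi\rho(w_N)\bigr)(\epsilon').
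\end{equation}
Here $\epsilon'$ is a permutation of $\epsilon$, and the words $u_j,w_i$ together use each letter $a_1,\ldots,a_m$ once. Every expression \eqref{word} with non-empty words $u_j$ arises in this way.

\vskip.05in
\emph{Step 2: injectivity.} A matrix $x\in\mathfrak{gl}(W)$ acts on $\mathsf S$ by the scalar $r\tr x$. On $Y$ we therefore have
$$c=\prod_jt(u_j)\cdot(w_1\otimes\cdots\otimes w_N)\,\xi^{\otimes N}(\epsilon'),$$
where the words are now multiplied out in $R$. Since $SL(W)$ is reductive, it follows that the coordinates of the $\xi^{\otimes N}(\epsilon)$ span $\CC[Y]_r$.

Regard exterior powers as spaces of antisymmetric tensors, and let $\mathsf S'=((\CC^r)^{\otimes N})^{SL_r}$. Then $\omega$ is a non-zero sign-equivariant tensor in $\mathsf S'\otimes\mathsf S$. It is non-degenerate, because both factors are irreducible. So the coordinates of $\pl=(1\otimes\xi^{\otimes N})\omega$ span $\CC[Y]_r$, which proves injectivity.

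\vskip.05in
\emph{Step 3: a candidate preimage.} Let $v$ be an $\fsl_r(R)$-invariant. It lies in $\mathsf S'\otimes V^{\otimes N}$, so $v=(1\otimes\hat v)\omega$ for a unique $S_N$-map $\hat v:\mathsf S\to V^{\otimes N}$. In terms of the matrix units of $\mathfrak{gl}_r$, invariance reads
$$\sum_iE_{\alpha\beta}^{(i)}a^{(i)}v=\delta_{\alpha\beta}\,t(a)v.$$
Apply $E_{\beta\alpha}^{(j)}$, sum over $\alpha$ and $\beta$, and use the antisymmetry of $v$. This gives
\begin{equation}\label{casimir}
\Bigl(t(a)+\sum_{i\neq j}a^{(i)}\,(i\,j)-r\,a^{(j)}\Bigr)\hat v(\epsilon)=0
\end{equation}
for all $a$, $j$ and $\epsilon$. We wish to define a linear form $\ell$ by prescribing, for $c$ as in \eqref{word},
\begin{equation}\label{ell}
\ell(c)=\prod_jt(u_j)\cdot(w_1\otimes\cdots\otimes w_N)\,\hat v(\epsilon').
\end{equation}
This will give $\ell(\pl)=v$. Formula \eqref{ell} does define a map $R^{\otimes m}\otimes I_m\to V^{\otimes N}$, which is $S_N$-equivariant and unchanged by renumbering the letters. We must show that it descends to $\overline I_m$, and then to $Y$.

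\vskip.05in
\emph{Step 4: descent to $\overline I_m$.} Let $J=\sum_{i\leq N}(i,N+1)$ be the Jucys--Murphy element. Let $Q\subset I_m$ be spanned by the vectors
$$\pi(J-r)\tau\otimes\epsilon,\qquad \pi\in S_{N+m},\ \tau\in S_m,\ \epsilon\in\mathsf S.$$
By Olshanskii's theorem \cite[Theorem 2.1.1]{Kl}, the centralizer of $S_N$ in $\CC[S_{N+m}]$ is generated by $S_m$, $J$ and the center of $\CC[S_N]$. Acting on the right, this centralizer surjects onto $\operatorname{End}_{S_{N+m}}(I_m)$. The submodule $Q$ is stable under right multiplication by $S_m$ and by $J-r$. Hence it is a sum of isotypic components.

On the summand of $I_1$ of shape $(r^d,1)$, the element $J$ acts by the content $-d\neq r$. So $Q$ contains the module induced from this summand. By the branching rule for symmetric groups, that module involves every shape in $I_m$ with more than $d$ rows. Thus $Q$ contains the kernel of $I_m\to\overline I_m$.

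It remains to see that \eqref{ell} vanishes on $Q$. After renumbering the letters, assume $\tau=1$. Taking the trace over the last $m-1$ factors does not affect $J-r$. It replaces $\pi$ and the letters by a product of traces, a word on each of the first $N+1$ factors, and an element of $S_{N+1}$. The traces, the words on the first $N$ factors, and left multiplication by $S_N$ only apply an operator to the value of $\ell$. We may therefore assume $m=1$, with letter $a$, and $\pi=1$ or $\pi=(j,N+1)$. In the first case the value is
$$\Bigl(\sum_ia^{(i)}-r\,t(a)\Bigr)\hat v(\epsilon)=0.$$
In the second case
$$\pi(J-r)=1+\sum_{i\neq j}(i\,j)\,\pi-r\pi,$$
and the value is the left side of \eqref{casimir}. So $\ell$ is well defined on the invariants of $\widetilde Y$ of degree $N$ in $\xi$.

\vskip.05in
\emph{Step 5: descent to $Y$.} The ideal of $Y$ is generated by the entries of
$$\rho(a)\rho(b)-\rho(ab),\qquad\rho(1)-1,\qquad a\xi-\xi\rho(a).$$
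By reductivity and Step 1, its invariants of degree $N$ in $\xi$ are spanned by the coordinates of expressions \eqref{word} in which one factor $\rho(\cdot)$ or $\xi$ has been replaced by one of these matrices. Formula \eqref{ell} kills them, since it depends only on the products of the words in $R$, and since $t(1)=d=\tr 1_W$.
\end{proof}

\section{The argument on the normalization}

Let $\nu:X\to C$ be the normalization. Choose a finite set $\Sigma\subset C$ which contains the singular points and meets every component. Put $C^\circ=C\setminus\Sigma$ and $P=\nu^{-1}(\Sigma)$. For $p\in P$, let $z_p$ be a local coordinate, and let $k_p$ be the value of $k$ on the component through $p$. Write $z=(z_p)$ and
$$R=\prod_{x\in\Sigma}\widehat\cO_{C,x}\ \subset\ O=\prod_{p\in P}\CC[[z_p]]\ \subset\ K=\prod_{p\in P}\CC((z_p)),$$
$$H_+=\prod_p\CC[[z_p]]^{k_p}\ \subset\ H=\prod_p\CC((z_p))^{k_p}.$$
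We denote the automorphism groups of the modules $H_+$ and $H$ by $GL_k(O)$ and $GL_k(K)$. Let $e_i$ and $f_{p,j}$ be the standard bases of $\CC^r$ and $\CC^{k_p}$. Signs caused by reordering wedge products play no role and will be ignored.

\subsection{The Fock space}
Consider the semi-infinite wedge space
$$\FF=\varinjlim_n\ \textstyle\bigwedge(\CC^r\otimes H/z^nH_+).$$
The transition maps multiply by the standard volume element of $\CC^r\otimes z^nH_+/z^{n+1}H_+$. The loop groups $SL_r(K)$ and $GL_k(K)$ act projectively on $\FF$. A lift $\hat g$ of an element $g$ amounts to a generator of the relative determinant of the lattices $\CC^r\otimes H_+$ and $g(\CC^r\otimes H_+)$. In particular $SL_r(O)$ and $GL_k(O)$ act linearly. Infinitesimally, we obtain commuting actions of the affine Lie algebras
$$\hg=\bigoplus_p\widehat{\fsl}_r\ \text{ at levels }k_p,\qquad \hh=\bigoplus_p\widehat{\mathfrak{gl}}_{k_p}\ \text{ at level }r.$$
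The lifts of elements of $GL_k(K)$ commute with $\hg$. We will use in particular the element $\sigma_p$ supported at $p$ and given by
$$f_{p,j}\mapsto f_{p,j+1}\quad(j<k_p),\qquad f_{p,k_p}\mapsto z_p^{-1}f_{p,1}.$$

Let $\lambda=(\lambda_p)$ be a tuple of Young diagrams, where $\lambda_p$ has at most $r$ rows and $k_p$ columns. The vector
$$v_\lambda=\bigwedge_p\ \bigwedge_{(i,j)\in\lambda_p}e_i\otimes z_p^{-1}f_{p,j}\ \in\ \textstyle\bigwedge(\CC^r\otimes H/H_+)$$
is a highest weight vector for both algebras, with weights $\lambda$ and $\lambda^t$. Let $\mathcal Y$ be the set of tuples in which every $\lambda_p$ has fewer than $r$ rows. It indexes the irreducible integrable highest weight $\hg$-modules $L_\lambda$ of levels $k_p$.

\begin{fact}[\cite{F}, {\cite[Theorem 4.2]{H}}]
Suppose $P$ is a single point. Then $\FF=\bigoplus_\mu L(\mu)\otimes N(\mu)$, where $\mu\in\mathbb Z^k$ runs over the weights with $\mu_1\geq\cdots\geq\mu_k\geq\mu_1-r$. Here $N(\mu)$ is the irreducible $\hh$-module of level $r$ and highest weight $\mu$, and $L(\mu)$ is one of the $L_\lambda$.
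\end{fact}

Write $\FF=\bigoplus_{\lambda\in\mathcal Y}L_\lambda\otimes N_\lambda$, where $N_\lambda\ni v_\lambda$ is the space of $\hg$-highest weight vectors of weight $\lambda$.

\begin{lemma}\label{stable}
A subspace of $\FF$ which is stable under $\hh$ and the $\hat\sigma_p^{\pm1}$ has the form $\bigoplus_{\lambda\in\mathcal Y}Z_\lambda\otimes N_\lambda$, for subspaces $Z_\lambda\subset L_\lambda$.
\end{lemma}

\begin{proof}
Take first a single point. The element $\sigma$ normalizes the Iwahori subgroup, so $\hat\sigma$ permutes the joint highest weight vectors. It changes their weights by
$$\mu\mapsto(\mu_k+r,\mu_1,\ldots,\mu_{k-1}).$$
Extend $\mu$ to a weakly decreasing sequence by $\mu_{j+k}=\mu_j-r$. Exactly one shift of this sequence satisfies $\mu_0\geq r>\mu_1$. In other words, each orbit contains exactly one weight $\lambda^t$ with $\lambda\in\mathcal Y$. Hence $N_\lambda$ is the sum of the $N(\mu)$ in that orbit.

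For any $P$, it follows that the irreducible $\hh$-summands of $\bigoplus_\lambda N_\lambda$ are pairwise non-isomorphic, and that the $\hat\sigma_p$ permute those of a given $N_\lambda$ transitively. This implies the lemma.
\end{proof}

The space which matters for the singular curve is
$$\DD=\FF^{\fsl_r(R)}=\bigoplus_{\lambda\in\mathcal Y}L_\lambda^R\otimes N_\lambda,\qquad L_\lambda^R:=L_\lambda^{\fsl_r(R)}.$$
Each $L^R_\lambda$ is finite dimensional, by the following standard argument. We have $R\supset z^cO$ for some $c$, so it suffices to treat a single point and the invariants of $z^c\fsl_r[[z]]$. The contravariant form makes these dual to $L_\lambda/z^{-c}\fsl_r[z^{-1}]L_\lambda$. This is a cyclic module over the finite dimensional Lie algebra $\fsl_r[z^{-1}]/z^{-c}$, which has a basis acting locally nilpotently. It is finite dimensional by the Poincar\'e--Birkhoff--Witt theorem.

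\vskip.05in
A \emph{framed module} $M$ over a $\CC$-algebra $T$ is given by a finite projective $T$-module $W$, an action on $W$ of a finite dimensional quotient of $R$, and an $R\otimes T$-linear map
$$\xi:W\to(H/z^nH_+)\otimes T.$$
We identify these data with their pullback to $H/z^{n+1}H_+$. The line $\delta(M)=\det(\CC^r\otimes W)$ does not depend on $n$. Neither does the Pl\"ucker vector
$$\pl(M)=\textstyle\bigwedge^{\rm top}(1\otimes\xi)\in\DD\otimes\delta(M)^{-1}.$$

Suppose $T$ is local Artinian. Pulling back to $H\otimes T$ identifies framed modules with finitely generated $T$-flat $R\otimes T$-modules $M$ equipped with an isomorphism $M\otimes_RK\cong H\otimes T$. To go back, note that for large $c$ the submodule $z^cM$ is torsion-free over $R$. It maps isomorphically onto a submodule of $H\otimes T$ containing some $z^nH_+\otimes T$, and $W=M/(z^nH_+\otimes T)$ is $T$-flat. In this description $g\in GL_k(K\otimes T)$ acts on framed modules. A lift $\hat g$ identifies $\delta(gM)$ with $\delta(M)$, and then $\pl(gM)=\hat g\pl(M)$.

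\begin{lemma}\label{plspan}
The coefficients of the vectors $\pl(M)$, for framed modules over local Artin algebras, span $\DD$.
\end{lemma}

\begin{proof}
The space $\DD$ is the union of the invariants in $\bigwedge(\CC^r\otimes V)$, for $V=z^{-n}H_+/z^nH_+$. The center of $SL_r$ shows that only degrees divisible by $r$ occur. Apply Proposition \ref{howe}, and note that a non-zero function on $Y$ remains non-zero on some local Artinian subscheme.
\end{proof}

\subsection{Theta functions with level structure}
Fix a trivialization of $E_0$ over $R$, and hence one of $\Lambda$. Let $\fB$ parametrize the rank $r$ bundles $E$ on $X$ with determinant $\nu^\star\Lambda$ and a compatible trivialization over $O$. Let $\fG$ parametrize the bundles $G$ on $X$ of multirank $k$ and arbitrary degrees, with an isomorphism $G\otimes O\cong H_+$. Both are inverse limits of smooth stacks, hence reduced. Lemma \ref{seesaw}, applied to $X$, gives line bundles $\cL$ and $\Theta$ on them. Put
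$$\mathsf A=H^0(\fB,\cL),\qquad\mathsf B=H^0(\fG,\Theta).$$
A point of $\fB$ defines a bundle on $C$, still denoted $E$, whose sections are those with expansion in $R^r\subset O^r$. This identifies $\cS$ with $[\fB/SL_r(R)]$. Since $SL_r(R)$ is connected,
\begin{equation}\label{invariants}
H^0(\cS,\cL)=\mathsf A^{\fsl_r(R)}.
\end{equation}

Given $G\in\fG$ and a framed module $M$, let $F(G,M)$ be the sheaf on $C$ obtained by gluing $G|_{C^\circ}$ to $M$. Explicitly, with $j:C^\circ\to C$ the inclusion,
\begin{equation}\label{glue}
0\to F(G,M)\to j_\star(G|_{C^\circ})\oplus W\to H/z^nH_+\to0.
\end{equation}
It is an extension of $W$ by $\nu_\star G(-nP)$, so
$$\mathcal D(E,F(G,M))=\mathcal D(E,G)\otimes\delta(M)^{-1}.$$

Vectors $v_1,\ldots,v_m\in\CC^r\otimes H/z^nH_+$ define a perfect complex on $\fB\times\fG$,
$$H^0(C^\circ,E\otimes G)\oplus\CC^m\longrightarrow\CC^r\otimes H/z^nH_+.$$
Without the summand $\CC^m$, it computes the cohomology of $E\otimes G(-nP)$. Where its Euler characteristic is zero, its determinant is a section of $\mathcal D(E,G)$. We extend this section by zero to the other components. It is multilinear and alternating in the $v_i$, and compatible with increasing $n$. We obtain an $SL_r(O)\times GL_k(O)$-equivariant map
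$$\vartheta:\FF\longrightarrow H^0(\fB\times\fG,\cL\boxtimes\Theta).$$
By \eqref{glue} and the uniqueness in Lemma \ref{seesaw},
\begin{equation}\label{thetapl}
\theta(E,F(G,M))=\vartheta(\pl M)(E,G).
\end{equation}
Here and below, sections over $\cC$ are extended by zero to sheaves with $\chi_\Lambda\neq0$.

Let $A_\lambda\subset\mathsf A$ and $B_\lambda\subset\mathsf B$ be the eigenspaces of the Iwahori subgroups with the same weights as $v_\lambda$. They are the spaces of parabolic theta functions of types $\lambda$ and $\lambda^t$ on the stacks of bundles on $X$ with flags at $P$. The section $\vartheta(v_\lambda)$ is the theta section of the parabolic tensor product
$$E\otimes G\subset(E\otimes G)_\lambda\subset E\otimes G(P),$$
in which the poles at $p$ are confined to the span of the $e_i\otimes f_{p,j}$ with $(i,j)\in\lambda_p$.

\begin{fact}[Oudompheng {\cite[\S1 and Theorem 4.10]{O}}]\label{parabolic}
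The spaces $A_\lambda$ and $B_\lambda$ are finite dimensional, and $\vartheta(v_\lambda)\in A_\lambda\otimes B_\lambda$ induces an isomorphism $A_\lambda^\vee\cong B_\lambda$.
\end{fact}

In \cite{O}, the curve is connected and the degree of $G$ is fixed so that $\chi((E\otimes G)_\lambda)=0$. The scalar automorphisms of $G$ show that the elements of $B_\lambda$ vanish in all other degrees. If no such degree exists, the center of $SL_r$ shows that $A_\lambda=0$ as well. For disconnected $X$, take the tensor product over the components.

For a closed point $G\in\fG$, let $\vartheta_G:\FF\to\mathsf A$ be the restriction of $\vartheta$. The following decomposition is well known (compare \cite{BL}, \cite{T}). We recall the proof in order to have the equivariance.

\begin{lemma}\label{peterweyl}
The algebra $\hg$ acts on $\mathsf A$, extending the action of $\fsl_r(O)$, so that all the maps $\vartheta_G$ are equivariant. Moreover $\mathsf A=\bigoplus_{\lambda\in\mathcal Y}L_\lambda\otimes A_\lambda$.
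\end{lemma}

\begin{proof}
The group $SL_r(K)$ acts on $\fB$ by regluing along $P$. Regluing does not change $E|_{C^\circ}$, so it changes $\mathcal D(E,G)$ by the relative determinant of two lattices in $\CC^r\otimes H$. The central extension which acts on $\FF$ therefore acts on $\mathcal D(\,\cdot\,,G)\cong\cL$, and $\vartheta_G$ is equivariant.

The group $SL_r(O)$ and the copies of $SL_2$ attached to the simple affine roots act algebraically on $\mathsf A$, by the argument for \eqref{kunneth}. Thus each vector is killed by all sufficiently long products of raising operators, and by a power of each simple lowering operator. By \cite[Theorem 10.7]{K}, such a module is a direct sum of irreducible integrable highest weight modules. This gives the decomposition.

The same theorem applies to $H^0(\fB,\cO)$, which has level zero and is hence a trivial module. Its elements are $SL_r(O)$-invariant, so they are constant. The actions on $\cL$ defined by two choices of $G$ thus differ by a character of $\hg$, which must vanish.
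\end{proof}

\subsection{Proof of Proposition \ref{span}}
By \eqref{invariants} and Lemma \ref{peterweyl},
\begin{equation}\label{factorization}
H^0(\cS,\cL)=\bigoplus_{\lambda\in\mathcal Y}L_\lambda^R\otimes A_\lambda,
\end{equation}
which is finite dimensional. By Fact \ref{parabolic}, the vectors $\vartheta_G(v_\lambda)$ span $A_\lambda$ as $G$ varies. For $m\in L_\lambda^R$ we have
$$m\otimes\vartheta_G(v_\lambda)=\vartheta_G(m\otimes v_\lambda),\qquad m\otimes v_\lambda\in\DD.$$
By Lemma \ref{plspan} and \eqref{thetapl}, this is a sum of coefficients of sections $\theta(\,\cdot\,,F(G,M))$.\qed

\subsection{Proof of Proposition \ref{bound}}
We first show that an arbitrary section of $\Theta$ is linear in the Pl\"ucker vector.

\begin{lemma}\label{phi}
For $s\in H^0(\cC,\Theta)$ there is a unique linear map $\phi_s:\DD\to\mathsf B$ such that
$$\phi_s(\pl M)(G)=s(F(G,M))$$
for all framed modules $M$. It is $GL_k(O)$-equivariant, and its kernel is stable under $\hh$ and $GL_k(K)$.
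\end{lemma}

\begin{proof}
Fix $d$, a module $V=z^{-n}H_+/z^nH_+$, and a finite dimensional quotient of $R$ acting on $V$. The scheme $Y$ of Section 3 carries a $GL(W)$-equivariant framed module $M$. The equivariant sections of $\delta(M)^{-1}$ form the finite dimensional space $\CC[Y]_r$. By Proposition \ref{howe}, the pullback of $s$ to $Y\times\fG$ is therefore an element of
$$\CC[Y]_r\otimes\mathsf B=\Hom\bigl(\textstyle\bigwedge^{rd}(\CC^r\otimes V)^{\fsl_r(R)},\mathsf B\bigr).$$
These maps are determined by their values on Pl\"ucker vectors. Hence they are compatible as $n$ and the quotient of $R$ grow, and together they define $\phi_s$.

Let $T$ be a local Artin algebra and $g\in GL_k(K\otimes T)$. Let $G^g$ be obtained from $G$ by keeping $G|_{C^\circ}$ and composing the trivialization over $K$ with $g^{-1}$. Then
$$F(G,gM)=F(G^g,M).$$
The choice of a lift $\hat g$ identifies $\delta(gM)$ with $\delta(M)$. It also identifies the fibers of $\Theta$ at $G$ and $G^g$, which differ by the same relative determinant. We conclude that
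\begin{equation}\label{reglue}
\phi_s(\hat gv)(G)=\phi_s(v)(G^g),
\end{equation}
first for Pl\"ucker vectors, and then for all $v\in\DD$ by Lemma \ref{plspan}. The remaining assertions follow by taking $T=\CC$ and $T=\CC[\varepsilon]/(\varepsilon^2)$.
\end{proof}

Now let $Z\subset H^0(\cC,\Theta)$ be a finite dimensional subspace. Since $\cC$ is locally of finite type, there are finitely many families $F$ over local Artin algebras such that no non-zero element of $Z$ vanishes on all of them. Choose $\Sigma$ so large that these families are locally free on $C^\circ$. Each then has the form $F(G,M)$. Namely, $M$ is the completion of $F$ along $\Sigma$ with any framing, and $G$ is obtained by gluing $F|_{C^\circ}$ to $H_+$. Hence $s\mapsto\phi_s$ is injective on $Z$.

By equivariance, $\phi_s$ maps $L_\lambda^R\otimes v_\lambda$ into $B_\lambda$. If these restrictions vanish for all $\lambda\in\mathcal Y$, then $\phi_s=0$ by Lemmas \ref{stable} and \ref{phi}. Using Fact \ref{parabolic} and \eqref{factorization}, we obtain
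$$\dim Z\leq\sum_{\lambda\in\mathcal Y}\dim L_\lambda^R\cdot\dim B_\lambda=h^0(\cS,\cL).$$
The right side does not depend on $\Sigma$ or $Z$. This proves Proposition \ref{bound}, and completes the proof of Theorem \ref{main}.\qed

\section{Restriction to semistable sheaves}

\subsection{Seminormal curves}
The argument here follows the factorization method of Narasimhan and Ramadas \cite{NR}.

\begin{lemma}\label{langton}
Let $s\in H^0(U,\Theta)$, and put $s(F)=0$ whenever $F$ is not semistable. For any flat family of sheaves of multirank $k$ over a smooth variety, this defines a regular section of $\Theta$.
\end{lemma}

\begin{proof}
It suffices to consider a family $F$ over $\CC[[t]]$ whose generic fiber is semistable and whose special fiber $F/tF$ is not, and to show that $s$ vanishes to positive order.

By Langton's theorem \cite[Theorem 2.B.1]{HL}, there is a subfamily $F'\subset F$ with the same generic fiber and with $F'/tF'$ semistable. Let $Q=F/F'$, and let $Q_j\subset Q$ be the kernel of $t^j$. Each $Q_j/Q_{j-1}$ embeds in $Q_1\subset F'/tF'$, so $\chi_\Lambda(Q)\leq0$.

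Semistable sheaves form an abelian category closed under extensions. If $\chi_\Lambda(Q)=0$, then $Q$ belongs to it, and so does $F/tF$, being an extension of $Q/tQ$ by $(F'/tF')/Q_1$. Hence $\chi_\Lambda(Q)<0$. Finally, $s$ is a section of $\Theta_{F'}=t^{-\chi_\Lambda(Q)}\Theta_F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seminormal}]
Seminormality means that the radical of $R$ is $zO$. Put $V=z^{-1}H_+/H_+=\bigoplus_{x\in\Sigma}V_x$. Its $R$-submodules are the subspaces $W=\bigoplus W_x$. They form a disjoint union $\mathbb G$ of products of Grassmannians. By the Borel--Weil theorem,
$$\DD_0=\textstyle\bigwedge(\CC^r\otimes V)^{\fsl_r(R)}$$
is dual to $H^0(\mathbb G,\delta^{-1})$, and is spanned by the Pl\"ucker vectors of the closed points of $\mathbb G$.

The space $L_\lambda^R$ lies in the top component of $L_\lambda$, so $L_\lambda^R\otimes v_\lambda\subset\DD_0$. The proof of Proposition \ref{span} then shows that the sections $\theta(\,\cdot\,,F)$, for closed points $F$, span $H^0(\cS,\cL)$. Only semistable $F$ contribute. Hence $H^0(\cS,\cL)^\vee\to H^0(U,\Theta)$ is injective. By Theorem \ref{main}, it remains to show that $h^0(U,\Theta)\leq h^0(\cS,\cL)$.

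By Lemma \ref{langton}, a section $s\in H^0(U,\Theta)$ defines a section on $\fG\times\mathbb G$, hence a $GL_k(O)$-equivariant map $\phi_s:\DD_0\to\mathsf B$. This map determines $s$. Indeed, every torsion-free $F$ equals $F(G,W)$ with $\nu_\star G=\mathcal I_\Sigma F$ and $W=F/\mathcal I_\Sigma F$.

Suppose that $\phi_s$ kills $L_\lambda^R\otimes v_\lambda$ for all $\lambda\in\mathcal Y$. We claim that $\phi_s=0$. By the skew Cauchy formula, $\DD_0$ is generated under $\prod_p GL_{k_p}$ by the invariants in the modules $U(\bigoplus_p\fsl_r)v_\lambda$, where now diagrams with $r$ rows are allowed. We show by induction on $|\lambda|$ that $\phi_s$ kills these invariants.

If $\lambda_p$ has $r$ rows, remove its first column to get a tuple $\kappa$ with $v_\lambda=\hat\sigma_pv_\kappa$. The invariants attached to $\kappa$ lie in $\bigwedge(\CC^r\otimes V')$, where $V'\subset V$ omits the basis vector $z_p^{-1}f_{p,k_p}$. So they are combinations of Pl\"ucker vectors of submodules of $V'$. The element $\sigma_p$ carries the corresponding lattices to lattices between $H_+$ and $z^{-1}H_+$. Thus \eqref{reglue} holds for these invariants with $g=\sigma_p$, and the claim follows.

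We conclude that $h^0(U,\Theta)\leq\sum_{\lambda\in\mathcal Y}\dim L_\lambda^R\cdot\dim B_\lambda=h^0(\cS,\cL)$.
\end{proof}

\subsection{Counterexamples}
Let $\langle\ ,\ \rangle$ be a non-degenerate symmetric form on $\CC^5$, and let $q_1,\ldots,q_{14}$ be general isotropic vectors. Quadratic forms on $\CC^5$ make up a space of dimension $15$. So the only ones vanishing at all the $q_l$ are the multiples of the given form, and in particular the $q_l$ span $\CC^5$. Put $q_0=0$.

Glue fifteen projective lines $C_0,\ldots,C_{14}$, with coordinates $z_l$, at their origins, so that the completed local ring at the common point is
\begin{equation}\label{ring}
R=\CC\ \oplus\ \Bigl\{\sum_lw_lz_l:\ \sum_lw_lq_l=0\Bigr\}\ \oplus\ z^2O.
\end{equation}
The resulting curve $C$ has arithmetic genus $5$. Its seminormalization $\overline C$ and all subcurves of $\overline C$ have arithmetic genus $0$. Take $r=2$ and $k=(4,1,\ldots,1)$, and let $\Lambda$ have degree $1$ on $C_0$ and $0$ on the other components. Then
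$$\chi_\Lambda(F)=2\chi(F)+\rk_0F,$$
and the sheaves in $\cC$ have $\chi(F)=-2$.

\begin{proof}[Proof of Theorem \ref{counter}(i)]
Suppose $F\in\cC$ is semistable. It is torsion-free; let $M\subset H$ be its completion at the singular point. By \eqref{ring}, there is a linear map
$$\CC^5\to\Hom(M,H/M)$$
sending $q_l$ to multiplication by $z_l$. For $l\geq1$, the image of this multiplication is a quotient of the line $z_lOM/z_l^2OM$. The $2\times2$ minors of our linear map are thus quadratic forms of rank at most $4$ which vanish at all the $q_l$. They must vanish identically.

A linear space of maps of rank at most one has a common kernel of codimension at most one, or else has all its images in one line. Since $z^2O\subset R$, the common kernel and $M+zOM$ are both modules over $\CC\oplus zO$. So there is a torsion-free sheaf $\overline F$ on $\overline C$ with $\overline F\subset F$ or $F\subset\overline F$, of colength at most one.

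In the first case, let $y$ be a general point of $C_0$. Then $\chi(\overline F(y))\geq-3+4>0$, so there is a non-zero map $\cO_{\overline C}(-y)\to\overline F$. Its image is the restriction of $\cO_{\overline C}(-y)$ to a subcurve. This subsheaf of $F$ has $\chi_\Lambda=1$ if the subcurve contains $C_0$, and $\chi_\Lambda=2$ otherwise.

In the second case $\chi(\overline F)<0$, so there is a non-zero map $\overline F\to\omega_{\overline C}$. The image of $F$ has finite colength in $\omega_\Gamma$ for some subcurve $\Gamma$. This quotient of $F$ has $\chi\leq-1$ and $\rk_0\leq1$, hence $\chi_\Lambda<0$. Both cases contradict semistability.

We now show that \eqref{factorization} has a non-zero summand, with $\Sigma$ the singular point. Take $\lambda_0=(4)$ and $\lambda_l=\emptyset$ for $l\geq1$. On $C_0$ let $E=\cO\oplus\cO(1)$, with a general trivialization, and $G=\cO(-2)^4$. On the other lines let $E=\cO^2$ and $G=\cO(-1)$. Then $(E\otimes G)_\lambda$ is a sum of copies of $\cO(-1)$ on each line. So $\vartheta(v_\lambda)\neq0$ and $A_\lambda\neq0$.

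Let $e\in\fsl_2$ be the raising operator. In the tensor product of the fourteen level one vacuum modules, consider the vector
$$u=\sum_{l,m\geq1}\langle q_l,q_m\rangle\,(ez_l^{-1})(ez_m^{-1})\,|0\rangle.$$
It is non-zero, and only terms with $l\neq m$ occur. Hence it is killed by $z^2\fsl_2(O)$. For $x\in\fsl_2$, the element $x\otimes\sum w_lz_l$ sends it to
$$2\tr(xe)\sum_m\Bigl\langle\sum_lw_lq_l,\ q_m\Bigr\rangle(ez_m^{-1})\,|0\rangle.$$
So $u$ is killed by $\fsl_2\otimes\mathfrak m_R$, where $\mathfrak m_R$ is the maximal ideal. Under the constant $\fsl_2$ it generates a copy of $\operatorname{Sym}^4\CC^2$. The top component of $L_{\lambda_0}$ is another such copy. The invariant tensor in their product is a non-zero element $m\in L_\lambda^R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(ii)]
Keep the notation, and put $v=m\otimes v_\lambda\in\DD$. Choose $E\in\fB$ with $\vartheta(v)(E,\,\cdot\,)\neq0$, and let $s=\theta(E,\,\cdot\,)$. By \eqref{thetapl} we have $\phi_s(v)\neq0$. On the other hand, $s$ vanishes at all closed points of $\cC$ by part (i). So $\phi_s(\pl M)=0$ for every framed module $M$ over $\CC$.

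Define $R'$ by \eqref{ring} with eighteen branches, replacing $q_0$ by four zero vectors. Let $C'$ be the integral curve obtained by gluing eighteen points of $\mathbb P^1$ into a singularity with ring $R'$. Primes will denote the objects of Section 4 for $C'$, with $r=2$, $\Lambda=\cO$ and $k=1$.

Match the four new branches with the four coordinates of $\CC((z_0))^4$. This identifies $H'$ with $H$ and $\FF'$ with $\FF$, and gives inclusions $R\subset R'$ and $GL_1(K')\subset GL_k(K)$. Thus $\DD'\subset\DD$. The components of $v$ at $z_0$ lie in $\bigwedge(\CC^2\otimes z_0^{-1}\CC^4)$, so $v\in\DD'$. By Lemmas \ref{stable} and \ref{phi},
$$\DD'\cap\ker\phi_s=\bigoplus_{\kappa\in\mathcal Y'}Z_\kappa\otimes N'_\kappa,$$
with $Z_\kappa\subsetneq (L'_\kappa)^{R'}$ for at least one $\kappa$. This subspace contains $\pl(M)$ for every framed $R'$-module $M$ over $\CC$. By \eqref{thetapl} and Lemma \ref{peterweyl}, the sections $\theta(\,\cdot\,,F)$, for semistable sheaves $F$ on $C'$, all lie in $\bigoplus Z_\kappa\otimes A'_\kappa$.

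It remains to check that $A'_\kappa\neq0$ whenever $(L'_\kappa)^{R'}\neq0$. The latter condition forces $|\kappa|=2n$ to be even. Take $E=\cO^2$ and $G=\cO(-1-n)$, and direct $n$ of the poles along each summand of $E$. Then $(E\otimes G)_\kappa=\cO(-1)^2$, so $A'_\kappa\neq0$. By \eqref{factorization}, the sections $\theta(\,\cdot\,,F)$ lie in a proper subspace of $H^0(\cS',\cL)$. A non-zero linear form vanishing on this subspace maps to zero in $H^0(U',\Theta)$.
\end{proof}

\begin{remark}\label{double}
Theorem \ref{main} does not extend to non-reduced curves. Let $C\subset\mathbb P^2$ be the double line $y^2=0$. Take $r=1$ and $\Lambda=\cO$, so that $\cS$ is a point, and let $\cC$ parametrize the sheaves of multiplicity one with $\chi=0$. The divisor of such a sheaf \cite[\S5.3]{MFK} is a line $y=ax+bw$, where $x,y,w$ are the homogeneous coordinates. So $a$ is a global function on $\cC$. On the family $\cO_{\{y=\varepsilon x\}}(-1)$ over the dual numbers, $\theta$ is a unit and $a=\varepsilon$. Thus $\theta$ and $a\theta$ are independent, and $h^0(\cC,\Theta)>1=h^0(\cS,\cL)$.
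\end{remark}

\end{document}
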